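\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand{\NN}{\mathbb{N}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\UU}{\mathcal{U}}\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}\newcommand{\CC}{\mathcal{C}}
\newcommand{\st}{\operatorname{st}}\newcommand{\card}{\operatorname{card}}
\newcommand{\Iso}{\operatorname{Iso}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Hilbert cubes detect nonseparable Hilbert manifolds}
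\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa$ be an infinite cardinal and $Q$ the Hilbert cube. We prove that a completely metrizable ANR $X$ of weight $\kappa$ is a manifold modelled on $l^2(\kappa)$ iff every map $\kappa\times Q\to X$ can be approximated by maps which send the cubes to a discrete family. Thus Toru\'nczyk's characterization of the separable Hilbert space holds in every weight, and his additional condition on noncompact polyhedra follows from a condition on compacta. The proof rests on the fact that the composite of two phantom maps, defined on a complex of any cardinality, is null-homotopic. We also characterize strong $Z$-sets by means of cubes, and remove the locally finite approximation property from the assumptions of a theorem of Banakh and Repov\v{s} on homogeneous spaces.
\end{abstract}
\maketitle

In \cite{tor1,tor2} Toru\'nczyk proved that a separable completely metrizable ANR $X$ is an $l^2$-manifold iff every sequence of maps of the Hilbert cube $Q$ into $X$ can be approximated by a sequence whose images form a discrete family. His characterization for an uncountable weight $\kappa$ is more complicated. Besides asking that $\kappa$ cells can be made discrete, it contains a second condition, on sequences of noncompact polyhedra with up to $\kappa$ vertices. This condition is now usually stated as the \textit{locally finite approximation property} (LFAP): the identity of $X$ has arbitrarily fine approximations $f_1,f_2,\ldots$ such that the family $\{f_n(X)\}$ is locally finite.

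To verify LFAP one has to move the whole space at once, and this has been the main obstacle in applications. Banakh and Zarichnyy \cite{b-z} extended the theorem of Dobrowolski and Toru\'nczyk \cite{d-t} on ANR groups to the nonseparable case, but had to assume LFAP. The same assumption occurs in the theorem of Banakh and Repov\v{s} \cite{b-r} on homogeneous metric spaces and in Banakh's description \cite{banakh} of homotopy dense subsets of Hilbert manifolds. Banakh and Cauty \cite{b-c} established LFAP for nonseparable convex sets in Fr\'echet spaces by methods of Banach space theory. Niemiec \cite{pn}, who recalls the problem on groups, avoided the difficulty for spaces of measurable functions by showing that they are homeomorphic to their countable powers. Characterizations by discrete families of cells are known for spaces which are countable unions of strong $Z$-sets (see Koshino \cite{koshino}), but Baire's theorem excludes complete spaces from this class.

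In this paper we show that compact test spaces suffice in every weight. Namely, \textit{a completely metrizable ANR $X$ of weight $\kappa$ is an $l^2(\kappa)$-manifold iff every family of $\kappa$ maps $Q\to X$ can be approximated by a family whose images form a discrete collection} (Theorem~\ref{thm:main}). The cube $Q$ cannot be replaced here by the finite-dimensional cubes taken one dimension at a time, already for $\kappa=\aleph_0$ (Bowers \cite{bowers}). In fact we prove that in any ANR, complete or not, LFAP may be tested on one cube at a time (Theorem~\ref{thm:LFAP}).

For separable spaces the passage from compacta to the whole space is elementary. The relevant polyhedra may be taken countable and locally finite, so each is the union of two discrete families of compacta, and two successive adjustments of a map are enough. For a general $k$-dimensional polyhedron the same method takes $k+1$ adjustments. Each of them weakens the estimate, and $k$ is unbounded. We get round this by a result of homotopy theory: the composite of two phantom maps is null-homotopic, whatever the dimension and the cardinality of the domain. For complexes with finite skeleta this is due to Gray and McGibbon \cite{g-m}, and for spectra it was proved by Christensen and Strickland \cite{c-s} and Neeman \cite{neeman}. The link with projective dimensions of flat modules also comes from the stable theory (see \cite{chr}). We need the statement for uncountable complexes and arbitrary target spaces. Knowing no reference for this case, we give a full proof.

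The plan of the paper is this. Section~1 contains notation and the known facts we use. Section~2 deals with phantom maps, and in Section~3 its result is turned into an extension lemma for homotopies. The characterization is proved in Section~4, together with its counterparts for incomplete spaces and for strong $Z$-sets. In the last part we remove LFAP from the theorem of Banakh and Repov\v{s}, which contains topological groups as a special case.

\section{Preliminaries}

Below $\NN=\{1,2,\ldots\}$, $I=[0,1]$ and $Q=I^{\omega}$. The letter $\kappa$ stands for an infinite cardinal, also regarded as a discrete space, and $w(X)$ is the weight of $X$. \textit{Maps} are continuous, ANR's and manifolds are metrizable, and families of sets are indexed families. The space $C(K,Y)$ of maps carries the compact-open topology, and complexes carry the weak topology. A \textit{singular cube} in $X$ is a map $I^m\to X$ with $m$ finite.

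For an open cover $\UU$ of $X$ and $A\subset X$, $\st(A,\UU)$ is the union of the members of $\UU$ which meet $A$. Two maps into $X$ are \textit{$\UU$-close} if their values at each point lie in a common member of $\UU$. They are \textit{$\UU$-homotopic} [\textit{$\eps$-homotopic}] if they are joined by a homotopy each of whose tracks lies in a member of $\UU$ [has diameter at most $\eps$].

\begin{Def}
Let $X$ be a metrizable space and $m\le\omega$. We say that $X$ has
\begin{enumerate}[(i)]
\item the \textit{$\kappa$-discrete $m$-cells property} if for every open cover $\UU$ each map $\kappa\times I^m\to X$ is $\UU$-close to a map $g$ such that the family $\{g(\{\alpha\}\times I^m)\}_{\alpha<\kappa}$ is discrete in $X$;
\item \textit{LFAP} if for every open cover $\UU$ there are maps $f_n\colon X\to X$ $(n\in\NN)$, $\UU$-close to the identity, such that the family $\{f_n(X)\}_{n\in\NN}$ is locally finite;
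\item \textit{cubical LFAP} if for every open cover $\UU$ there is a locally finite family $\{C_n\}_{n\in\NN}$ of subsets of $X$ such that, for every $n$, each singular cube in $X$ is $\UU$-close to a singular cube in $C_n$.
\end{enumerate}
\end{Def}

In (iii) the approximations of different cubes need not be related in any way. We shall use Toru\'nczyk's theorem in the following form.

\begin{Thm}[\cite{tor1,tor2}; cf.\ {\cite[Theorem~4.1]{b-r}}]\label{thm:tor}
A completely metrizable ANR $X$ with $w(X)\le\kappa$ is an $l^2(\kappa)$-manifold iff it has LFAP and the $\kappa$-discrete $m$-cells property for every finite $m$. In that case, for every open cover $\UU$, each map into $X$ from a completely metrizable space of weight at most $\kappa$ is $\UU$-close to a closed embedding.
\end{Thm}

The next facts on a metrizable space $X$ are standard (see \cite{be-pe,hu}).
\begin{enumerate}[({A}1)]
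\item For every open cover of $X$ there is a compatible metric whose open balls of radius $3$ refine this cover.
\item If $X$ is an ANR, then $X$ is locally contractible and has the homotopy type of a simplicial complex. Its open subsets and its products with compact polyhedra are ANR's.
\item If $X$ is an ANR, then for every open cover $\UU$ there is an open cover $\VV$ such that any two $\VV$-close maps into $X$ are $\UU$-homotopic.
\item Every locally bounded function $X\to\RR$ is majorized by a map.
\item Every open cover of $X$ has a locally finite open refinement $\{U_v\}_{v\in V}$ for which there are numbers $m_v\in\NN$ such that each point of $U_v$ belongs to at most $m_v$ members of the refinement.
\end{enumerate}
To get (A5), take a locally finite open refinement and a map $t$ which majorizes its multiplicity, and intersect its members with the sets $\{k-1<t<k+1\}$, $k\in\NN$.

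\section{Phantom maps}

A map $a\colon Y\to Y'$ between arbitrary topological spaces is called \textit{phantom} if $a\circ u$ is null-homotopic for every map $u$ of a nonempty compact polyhedron into $Y$. The same then holds for maps $u$ of finite CW complexes. Homotopies are free unless stated otherwise.

We begin with a known algebraic result (see \cite{g-j}), whose short proof we recall.

\begin{Lem}\label{lem:flat}
Every flat module $M$ over a countable ring has projective dimension at most $1$.
\end{Lem}
\begin{proof}
A countable flat module is countably presented, so by Lazard's theorem it is the direct limit of a sequence of finitely generated free modules $F_n$. It therefore has a resolution $0\to\bigoplus F_n\to\bigoplus F_n$, and the assertion holds for it.

Over a countable ring every element of a module lies in a countable pure submodule. A pure submodule of a flat module is flat and has flat quotient, and direct limits of flat modules are flat. By transfinite induction, $M$ is thus the union of a continuous well-ordered chain of submodules $M_\xi$, with $M_0=0$, such that each $M/M_\xi$ is flat and each $M_{\xi+1}/M_\xi$ is countable and flat. By Auslander's lemma, the projective dimension of $M$ does not exceed the supremum of the projective dimensions of the modules $M_{\xi+1}/M_\xi$.
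\end{proof}

Fix a nonempty simplicial complex $P$ and let $D$ be the directed set of its nonempty finite subcomplexes. An \textit{$s$-chain} is a sequence $c=(K_0\subsetneq\ldots\subsetneq K_s)$ in $D$. We put $K(c)=K_0$ and denote by $\partial_ic$ the chain obtained by omitting $K_i$. Let $T$ be a contravariant functor from the category of compact polyhedra and homotopy classes of maps to the category of Abelian groups. Consider the cochain complex
\begin{equation}\label{eqn:cochain}
C^s=\prod_{s\text{-chains }c}T(K(c)),\qquad
(\delta z)(c)=z(\partial_0c)\bigr|_{K(c)}+\sum_{i\ge1}(-1)^iz(\partial_ic),
\end{equation}
where the restriction is induced by the inclusion $K_0\subset K_1$.

\begin{Lem}\label{lem:lim}
Every cocycle of degree $s\ge2$ in \eqref{eqn:cochain} is a coboundary.
\end{Lem}
\begin{proof}
By the simplicial approximation theorem, the domain of $T$ is equivalent to a full subcategory $\CC$ with countably many morphisms. We fix a homeomorphism of each $K\in D$ onto an object of $\CC$, and so regard the members of $D$ and their inclusions as objects and morphisms of $\CC$.

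Make the free Abelian group on the morphisms of $\CC$ a ring by putting $gf=g\circ f$ if the composite is defined and $gf=0$ otherwise. Adjoin a unit to get a countable ring $R$. The group $N=\bigoplus_{K\in\CC}T(K)$ is a right $R$-module, on which a morphism $f\colon K\to K'$ acts by $T(f)$ on $T(K')$ and by zero on the other summands. If $e_K$ is the identity of $K$, then $L_K=e_KR$ is a projective module, which depends covariantly on $K$ (by left multiplication), and $\Hom_R(L_K,N)=T(K)$ naturally in $K$.

Put $F_s=\bigoplus_{s\text{-chains }c}L_{K(c)}$ and
\[
\partial(x,c)=(\iota x,\partial_0c)+\sum_{i\ge1}(-1)^i(x,\partial_ic),
\]
where $\iota$ is the inclusion $K_0\subset K_1$. The complex $F_*$ is exact in positive degrees. Indeed, any of its elements involves only chains of subcomplexes of a single $K\in D$. On the part of $F_*$ spanned by such chains, a contracting homotopy in positive degrees is obtained by appending $K$ to an $s$-chain, with the sign $(-1)^{s+1}$, and sending the chains which already end with $K$ to zero.

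So $F_*$ is a projective resolution of the module $M=\varinjlim_{K\in D}L_K$, which is flat. Since $C^*=\Hom_R(F_*,N)$, the $s$-th cohomology group of \eqref{eqn:cochain} is $\Ext^s_R(M,N)$. It vanishes for $s\ge2$ by Lemma~\ref{lem:flat}.
\end{proof}

We now come to the main result of the section. Its proof uses the obstruction theory for maps on homotopy colimits (cf.\ \cite{b-k,woj}).

\begin{Thm}\label{thm:phantom}
Let $P$ be a nonempty space with the homotopy type of a simplicial complex. If $a\colon P\to Y$ and $b\colon Y\to Y'$ are phantom maps, then $b\circ a$ is null-homotopic.
\end{Thm}
\begin{proof}
We may assume that $P$ is a simplicial complex. Let $|D|$ be the simplicial complex whose simplices $|c|$ correspond to the chains $c$ in $D$. Consider the subcomplex $W=\bigcup_cK(c)\times|c|$ of the CW complex $P\times|D|$, and let $W^s$ be its part over the $s$-skeleton of $|D|$. Thus $W^s$ is obtained from $W^{s-1}$ by attaching $K(c)\times|c|$ along $K(c)\times\partial|c|$ for each $s$-chain $c$.

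The projection $\pi\colon W\to P$ is a homotopy equivalence. To see this, let $W_K$, for $K\in D$, be the union of the sets $K(c)\times|c|$ over all chains of subcomplexes of $K$. Moving the second coordinate linearly towards the vertex $K$, we deform $W_K$ onto $K\times\{K\}$. Hence $\pi\colon W_K\to K$ is a homotopy equivalence. Every compact subset of $W$ [of $P$] lies in some $W_K$ [in some $K$], so $\pi$ is a weak equivalence and Whitehead's theorem applies. It is therefore enough to show that $ba\pi$ is null-homotopic.

As $a$ is phantom, $a(P)$ lies in the path component of a single point $y$, and $a\pi|_{W^0}$ is homotopic to the constant $y$. By the homotopy extension property, $a\pi$ is homotopic to a map $\varphi$ with $\varphi(W^0)=\{y\}$. For each $1$-chain $c$, $\varphi$ induces a pointed map of the finite CW complex $(K(c)\times|c|)/(K(c)\times\partial|c|)$ into $Y$. Its composite with $b$ is null-homotopic. It is then null-homotopic also as a pointed map, because the action of the fundamental group fixes the class of the constant map. So $ba\pi$ is homotopic to a map which sends $W^1$ to $y'=b(y)$.

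We claim that for $s\ge2$ every map $\psi\colon W\to Y'$ with $\psi(W^{s-1})=\{y'\}$ is homotopic rel $W^{s-2}$ to a map which sends $W^s$ to $y'$. This will finish the proof: the resulting homotopies are eventually stationary on each $W^s$, so their infinite concatenation is a null-homotopy.

To prove the claim, let $T(K)=\pi_s(C(K,Y'))$, with the constant map $y'$ as the base point. This is a functor of the kind considered above. For a chain $c$, let $\psi_c\colon|c|\to C(K(c),Y')$ be adjoint to the restriction of $\psi$. If $c$ is an $s$-chain, $\psi_c$ represents an element $z(c)\in T(K(c))$. The homotopy addition theorem, applied to $\psi_c$ for $(s+1)$-chains $c$, gives $\delta z=0$. By Lemma~\ref{lem:lim}, $z=\delta w$ for some $w\in C^{s-1}$.

Define $\Psi\colon W^{s-1}\times I\to Y'$ so that it equals $y'$ on $W^{s-2}\times I$ and on $W^{s-1}\times\{0,1\}$, and so that for each $(s-1)$-chain $c$ the adjoint map $|c|\times I\to C(K(c),Y')$ represents $\pm w(c)$. Extend $\Psi$ to a homotopy on $W$ starting at $\psi$, and let $\psi'$ be its final map. Then $\psi'(W^{s-1})=\{y'\}$, so $\psi'$ also defines a cochain $z'$. The homotopy addition theorem, applied to the boundary of $|c|\times I$ for $s$-chains $c$, shows that $z'=z-\delta w=0$ for a suitable choice of the sign (which depends only on $s$). Thus $\psi'|_{W^s}$ is homotopic rel $W^{s-1}$ to the constant map, and it remains to extend this homotopy over $W$.
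\end{proof}

\section{Compressions}

For a compact polyhedron $K$, let $CK$ be the cone with base $K$. If $K$ is empty, $CK$ is a point.

\begin{Def}
Let $(Z,A)\subset(Z',A')$ be pairs of spaces. We write $(Z,A)\prec(Z',A')$ if for every compact polyhedron $K$, possibly empty, each map $(CK,K)\to(Z,A)$ is homotopic, through maps $(CK,K)\to(Z',A')$, to a map with values in $A'$.
\end{Def}

Let $E(Z,A)$ be the space of all paths $\gamma\colon I\to Z$ with $\gamma(1)\in A$. For $z\in Z$, let $E_z(Z,A)$ consist of those of them which start at $z$. Concatenation of paths is denoted by $*$ and reversal by a bar.

\begin{Lem}\label{lem:fibre}
If $(Z,A)\prec(Z',A')$ and $z\in Z$, then $E_z(Z',A')$ is nonempty and the inclusion $E_z(Z,A)\to E_z(Z',A')$ is a phantom map.
\end{Lem}
\begin{proof}
The first assertion is the case of empty $K$. Now let $K$ be nonempty. A map $K\to E_z(Z,A)$ is the same as a map $u_0\colon(CK,K)\to(Z,A)$ which sends the vertex to $z$. Let $(u_s)_{s\in I}$ be a homotopy as in the definition of $\prec$, and let $\beta$ be the track of the vertex. To $k\in K$ and $s\in I$ assign the path which follows $\beta|_{[0,s]}$ during the time $[0,s/2]$, and then follows the image under $u_s$ of the segment from the vertex to $k$. This is a homotopy in $E_z(Z',A')$ which starts at the given map. For $s=1$ the second half of each path lies in $A'$, so it may be shrunk to its initial point without leaving $E_z(Z',A')$. The resulting path does not depend on $k$.
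\end{proof}

\begin{Lem}\label{lem:extend}
Let $(Z_0,A_0)\prec(Z_1,A_1)\prec(Z_2,A_2)$ and let $U\subset Z_0$ be a nonempty ANR which is contractible in $Z_0$.
\begin{enumerate}[\upshape(A)]
\item If $U\subset A_0$, then $U$ is contractible in $A_2$.
\item Let $\Delta$ be a simplex and $\omega\colon U\times\partial\Delta\to E(Z_0,A_0)$ a map such that each path $\omega(x,t)$ starts at $x$. Then $\omega$ extends to a map $U\times\Delta\to E(Z_2,A_2)$ with the same property.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose $z\in Z_0$ and paths $p_x$ in $Z_0$ from $z$ to $x$ which depend continuously on $x\in U$. By Lemma~\ref{lem:fibre}, Theorem~\ref{thm:phantom} and (A2), every map of a nonempty ANR into $E_z(Z_0,A_0)$ is null-homotopic in $E_z(Z_2,A_2)$.

(A): Apply this to the map $x\mapsto p_x$ and evaluate the paths at $1$.

(B): If $\Delta$ is a point, take any $\gamma\in E_z(Z_2,A_2)$ and assign $\bar p_x*\gamma$ to $x$. Otherwise the map $(x,t)\mapsto p_x*\omega(x,t)$ is homotopic in $E_z(Z_2,A_2)$ to a constant $\gamma$. So there are homotopies
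\[
\omega(x,t)\simeq\bar p_x*\bigl(p_x*\omega(x,t)\bigr)\simeq\bar p_x*\gamma
\]
in $E(Z_2,A_2)$ during which the path assigned to $(x,t)$ always starts at $x$. The last map is independent of $t$. Since $\Delta$ is the cone over $\partial\Delta$, these homotopies define the required extension.
\end{proof}

\section{Main results}

The two principal results of the paper read as follows.

\begin{Thm}\label{thm:main}
A completely metrizable ANR $X$ with $w(X)\le\kappa$ is an $l^2(\kappa)$-manifold iff it has the $\kappa$-discrete $\omega$-cells property, that is, iff for every open cover $\UU$ of $X$ each map $\kappa\times Q\to X$ is $\UU$-close to a map which sends the cubes $\{\alpha\}\times Q$ to a discrete family.
\end{Thm}

\begin{Thm}\label{thm:LFAP}
An ANR has LFAP iff it has cubical LFAP.
\end{Thm}

Both will be deduced from the next lemma. In its proof the identity is deformed by induction over the simplices of a nerve. The number of steps is only locally bounded, and a point which needs many steps may be carried to a place where few were expected. We therefore first contract each member of the cover inside a set which, away from that member, is controlled by just two functions $h_1$ and $h_2$. All later steps take place in slight enlargements of these sets.

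\begin{Lem}\label{lem:main}
Let $X$ be an ANR, $\HH$ a family of maps $X\to\RR$ and $\Lambda\subset\NN$. Suppose that for every open cover $\VV$ there is $h\in\HH$ such that, for every $n\in\Lambda$, each singular cube in $X$ is $\VV$-close to a singular cube in $\{h\ge n+1\}$.

Then for every open cover $\UU$ there are $h_1,h_2,\ldots\in\HH$ and maps $f_n\colon X\to X$ $(n\in\Lambda)$, $\UU$-close to the identity, with the following property. For each point of $X$ there are a neighbourhood $O$ of it and $m\in\NN$ such that
\begin{equation}\label{eqn:aim}
\max(h_1,\ldots,h_m)>n\quad\text{on }O\cap f_n(X),\text{ for every }n\in\Lambda.
\end{equation}
\end{Lem}
\begin{proof}
\textit{Step 1: choices which do not depend on $n$.}
Let $d$ be a metric given by (A1) for $\UU$. By (A2) and (A5) there are a locally finite cover $\{U_v\}_{v\in V}$ by nonempty open sets, numbers $m_v$ as in (A5), and sets $B_v\supset U_v$ of $d$-diameter less than $1$, such that $U_v$ is contractible in $B_v$. Using (A1) again and adding $d$, we find a compatible metric $\varrho\ge d$ such that every $\varrho$-ball of radius $3$ meets only finitely many $U_v$.

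Choose inductively open covers $\UU_j$ and functions $h_j\in\HH$ $(j\in\NN)$, in the order $\UU_1,h_1,\UU_2,h_2,\ldots$, so that:
\begin{enumerate}[(a)]
\item each member of $\UU_j$ has $\varrho$-diameter less than $2^{-j}$, and each of $h_1,\ldots,h_{j-1}$ oscillates on it by less than $2^{-j}$;
\item for every $n\in\Lambda$ and every compact polyhedron $K$, each map $CK\to X$ is $\UU_j$-homotopic to a map into $\{h_j\ge n+1\}$.
\end{enumerate}
Condition (b) can be met thanks to the assumption and (A3), since $CK$ is a retract of a finite-dimensional cube. We write $\st_jA$ for $\st(A,\UU_j)$.

\textit{Step 2: auxiliary sets.}
Fix $n\in\Lambda$ and put $H^j=\{h_j\ge n+1\}$. By (b), for any pairs $(Z,A)$ and $(Z',A')$ of subsets of $X$,
\begin{equation}\label{eqn:prec}
\st_jZ\subset Z'\ \text{ and }\ \st_jA\cup(H^j\cap\st_jZ)\subset A'
\ \Longrightarrow\ (Z,A)\prec(Z',A').
\end{equation}
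Put $G^0=\varnothing$, $B_v^0=B_v$, $Z_v^0=U_v$, and for $j\ge1$ let
\begin{gather*}
G^j=\st_jG^{j-1}\cup H^j,\qquad B_v^j=\st_jB_v^{j-1},\\
Z_v^j=\begin{cases}\st_jZ_v^{j-1}\cup(H^j\cap B_v^j)&\text{if }j\le2,\\ \st_jZ_v^{j-1}&\text{if }j\ge3.\end{cases}
\end{gather*}
All these sets increase with $j$, and $Z_v^j\subset B_v^j$. Since $\sum_j2^{-j}=1$, (a) yields:
\begin{enumerate}[(Z1)]
\item if $y\in G^j$, then $\max(h_1,\ldots,h_j)(y)>n$;
\item if $y\in Z_v^j$, then $\varrho(y,U_v)<1$ or $\max(h_1,h_2)(y)>n$;
\item if $x\in U_v$ and $y\in Z_v^j$, then $d(x,y)<2$.
\end{enumerate}
By \eqref{eqn:prec}, $(B_v^0,Z_v^0)\prec(B_v^1,Z_v^1)\prec(B_v^2,Z_v^2)$. So Lemma~\ref{lem:extend}--(A) gives:
\begin{enumerate}[(Z1)]\setcounter{enumi}{3}
\item $U_v$ is contractible in $Z_v^2$.
\end{enumerate}

\textit{Step 3: construction of $f_n$.}
Let $\Sigma$ be the family of all nonempty finite sets $\sigma\subset V$ for which $U_\sigma=\bigcap_{v\in\sigma}U_v$ is nonempty. Let $\Delta_\sigma$ be the simplex with vertex set $\sigma$. Put
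\[
Z_\sigma^j=\bigcup_{v\in\sigma}Z_v^j,\qquad A_\sigma^j=Z_\sigma^j\cap G^j.
\]
These sets increase with both $j$ and $\sigma$. By \eqref{eqn:prec}, $(Z_\sigma^{j-1},A_\sigma^{j-1})\prec(Z_\sigma^j,A_\sigma^j)$ for every $j\ge1$. By induction on $k=\card\sigma$ we construct maps
\[
\omega_\sigma\colon U_\sigma\times\Delta_\sigma\to E(Z_\sigma^{2k+2},A_\sigma^{2k+2})\qquad(\sigma\in\Sigma)
\]
such that $\omega_\sigma(x,t)$ starts at $x$, and $\omega_\sigma=\omega_\tau$ on $U_\sigma\times\Delta_\tau$ whenever $\varnothing\ne\tau\subset\sigma$.

The maps $\omega_\tau$ already defined for proper subsets $\tau$ of $\sigma$ agree with each other. They thus give a map $U_\sigma\times\partial\Delta_\sigma\to E(Z_\sigma^{2k},A_\sigma^{2k})$ (whose domain is empty if $k=1$). By (Z4), $U_\sigma$ is contractible in $Z_\sigma^{2k}$. Hence Lemma~\ref{lem:extend}--(B), applied to the pairs with indices $2k$, $2k+1$ and $2k+2$, provides $\omega_\sigma$.

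Let $\lambda=(\lambda_v)_{v\in V}$ be a partition of unity such that the closed support of $\lambda_v$ lies in $U_v$. Put
\[
f_n(x)=\omega_\sigma(x,\lambda(x))(1),
\]
where $\sigma\in\Sigma$ is any set with $x\in U_\sigma$ and $\lambda(x)\in\Delta_\sigma$. The value does not depend on $\sigma$, since every such $\sigma$ contains $\{v\colon\lambda_v(x)>0\}$. The set of all $v$ such that a given point belongs to the support of $\lambda_v$ may serve as $\sigma$ throughout a neighbourhood of that point. So $f_n$ is continuous. By (Z3), $d(x,f_n(x))<2$, and thus $f_n$ is $\UU$-close to the identity.

\textit{Step 4: proof of \eqref{eqn:aim}.}
Fix $y_0\in X$ and let $O$ be the $\varrho$-ball of radius $1$ about $y_0$. Let $V_0$ be the finite set of all $v$ for which $U_v$ meets the concentric ball of radius $3$, and put $m=2+2\max_{v\in V_0}m_v$. Neither $O$ nor $m$ depends on $n$.

Let $y\in O\cap f_n(X)$. Then $y\in Z_v^{2k+2}\cap G^{2k+2}$ for some $\sigma\in\Sigma$ and $v\in\sigma$, where $k=\card\sigma\le m_v$. If $\max(h_1,h_2)(y)>n$, we are done. Otherwise (Z2) shows that $v\in V_0$. Then $2k+2\le m$, and (Z1) finishes the proof.
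\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LFAP}]
LFAP implies cubical LFAP, with $C_n=f_n(X)$. Conversely, for every locally finite family $\{C_n\}_{n\in\NN}$ there is, by (A4), a map $h\colon X\to\RR$ such that $h\ge n+1$ on $C_n$ for all $n$. So an ANR with cubical LFAP satisfies the assumption of Lemma~\ref{lem:main}, where $\HH$ consists of all maps $X\to\RR$ and $\Lambda=\NN$. In \eqref{eqn:aim} we may shrink $O$ so that $h_1,\ldots,h_m$ are bounded on it. Then $O$ meets $f_n(X)$ for only finitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from the last part of Theorem~\ref{thm:tor}. Suppose now that $X$ has the $\kappa$-discrete $\omega$-cells property. As $I^m$ is a retract of $Q$, $X$ has the $\kappa$-discrete $m$-cells property for all finite $m$. By Theorems \ref{thm:tor} and~\ref{thm:LFAP}, it remains to check cubical LFAP.

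Let $\UU$ be an open cover and $\VV$ an open star-refinement of it. Since $w(C(Q,X))\le\kappa$, there is a dense family $\{u_\alpha\}_{\alpha<\kappa}$ in $C(Q,X)$. Repeat each $u_\alpha$ countably many times and apply the assumption. We obtain maps $g_{\alpha,n}\colon Q\to X$ $(\alpha<\kappa,\ n\in\NN)$ whose images form a discrete family and such that $g_{\alpha,n}$ is $\VV$-close to $u_\alpha$. The sets $C_n=\bigcup_\alpha g_{\alpha,n}(Q)$ form a discrete family as well. Every map $Q\to X$ is $\VV$-close to some $u_\alpha$, and hence $\UU$-close to $g_{\alpha,n}$ for all $n$. Since every singular cube extends over $Q$, the proof is complete.
\end{proof}

Banakh \cite{banakh} proved that a connected ANR of weight $\kappa$ which has LFAP and the $\kappa$-discrete $m$-cells property for all finite $m$ is homeomorphic to a homotopy dense subset of a Hilbert manifold. Completeness played no role in our verification of these two properties, so we get

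\begin{Cor}
Every connected ANR of weight $\kappa$ with the $\kappa$-discrete $\omega$-cells property is homeomorphic to a homotopy dense subset of a Hilbert manifold.
\end{Cor}

A closed set $A\subset X$ is a \textit{strong $Z$-set} if for every open cover $\UU$ there is a map $f\colon X\to X$, $\UU$-close to the identity, such that the closure of $f(X)$ misses $A$. These sets, too, are detected by cubes.

\begin{Cor}
A closed subset $A$ of an ANR $X$ is a strong $Z$-set iff for every open cover $\UU$ of $X$ there is a neighbourhood $N$ of $A$ such that each singular cube in $X$ is $\UU$-close to a singular cube in $X\setminus N$.
\end{Cor}
\begin{proof}
Necessity is clear. For the converse, let $\HH$ consist of all maps $X\to\RR$ which vanish on $A$, and let $\Lambda=\{1\}$. By Urysohn's lemma, the assumption of Lemma~\ref{lem:main} holds. For a point of $A$ we may shrink $O$ in \eqref{eqn:aim} so that $h_1,\ldots,h_m<1$ on $O$. Then $O$ misses $f_1(X)$.
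\end{proof}

\section{Homogeneous spaces}

For a metric space $(X,d)$, let $\Iso(X)$ be the group of its bijective isometries with the topology of pointwise convergence. It is a topological group which acts continuously on $X$. Open balls are denoted by $B(x,r)$.

\begin{Def}[\cite{b-r}]
A metric space $X$ is \textit{isometrically homogeneous} if $\Iso(X)$ acts transitively on $X$. It is \textit{$I^{<\omega}{\sim}$homogeneous} if there is $\theta\in X$ such that every singular cube $u\colon I^m\to X$ is a uniform limit of maps of the form $q\mapsto g(q)\theta$, where $g\colon I^m\to\Iso(X)$ is continuous.
\end{Def}

Banakh and Repov\v{s} \cite[Theorem~1.3]{b-r} proved that a completely metrizable ANR with both these properties is a manifold modelled on a Hilbert space, provided that it is locally separable or has LFAP. Here only cubes are assumed to lift to the isometry group, so there is no evident way to move the whole space. Theorem~\ref{thm:LFAP} makes this unnecessary.

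\begin{Thm}\label{thm:homog}
Let $X$ be an isometrically homogeneous and $I^{<\omega}{\sim}$homogeneous metric space. If $X$ is a completely metrizable ANR, then it is a manifold modelled on a (finite- or infinite-dimensional) Hilbert space.
\end{Thm}

We first replace open covers by constants. The argument follows \cite[Lemma~1]{d-t} and \cite[Lemma~1]{b-c}.

\begin{Lem}\label{lem:metric}
Let $(X,d)$ be a metric space. Suppose that for every $\eps>0$ there are $\delta>0$ and sets $F_1,F_2,\ldots\subset X$ at mutual distances at least $\delta$ such that, for every $n$, each singular cube in $X$ is $\eps$-homotopic to a singular cube in $F_n$. Then $X$ has cubical LFAP.
\end{Lem}
\begin{proof}
Given an open cover $\UU$, take a $1$-Lipschitz function $e\colon X\to(0,1]$ such that the balls $B(x,e(x))$ refine $\UU$. Choose inductively numbers $\eps_k>0$ $(k\in\NN)$, with corresponding $\delta_k$ and $F_n^k$, so that
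\[
\eps_k\le2^{-k-3},\qquad\eps_{k+1}\le\min(\eps_k/2,\delta_k/8).
\]
Put
\[
C_n=\bigcup_{k\in\NN}\{x\in X\colon\ e(x)\le2^{-k+2},\ d(x,F_n^k)\le\delta_k/4\}.
\]
Near a given point only finitely many $k$ contribute to these unions, and for fixed $k$ the sets with different $n$ are at distance at least $\delta_k/2$. So $\{C_n\}_{n\in\NN}$ is locally finite.

Let $\chi_k\colon(0,1]\to I$ be a map equal to $1$ on $[2^{-k},2^{-k+1}]$ and to $0$ off $(2^{-k-1},2^{-k+2})$. Fix $n$ and a singular cube $u=u_0$. Having defined $u_{k-1}$, take an $\eps_k$-homotopy $\Phi_k$ from $u_{k-1}$ to a singular cube in $F_n^k$ and put
\[
u_k(q)=\Phi_k\bigl(q,\chi_k(e(u(q)))\bigr).
\]
Since $e\circ u$ is bounded away from $0$, the sequence $(u_k)$ is eventually equal to a singular cube $u'$.

Fix $q$ and take $k$ with $2^{-k}\le e(u(q))\le2^{-k+1}$. Only the steps with indices at least $k-1$ move the value at $q$. Hence $d(u(q),u'(q))\le2^{-k-1}<e(u(q))$ and $e(u'(q))\le2^{-k+2}$. Moreover, $u_k(q)\in F_n^k$ and $d(u_k(q),u'(q))\le2\eps_{k+1}\le\delta_k/4$. So $u'$ is $\UU$-close to $u$ and takes values in $C_n$.
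\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
By the quoted result of \cite{b-r} and homogeneity, we may assume that no ball of $X$ is separable, and it suffices to establish LFAP. In view of Theorem~\ref{thm:LFAP}, we only have to verify the assumption of Lemma~\ref{lem:metric}.

Fix $\eps>0$ and take $r>0$ such that $B(\theta,r)$ is contractible in $B(\theta,\eps/2)$. By homogeneity, distinct components of $X$ are at distance at least $r$. We claim that there are $\delta\in(0,r)$ and an infinite $3\delta$-separated set $S\subset B(\theta,r)$ such that each component of $X$ is covered by $\tau=\card S$ balls of radius $r/4$.

Indeed, let $S_0$ be a maximal $(r/4)$-separated subset of $B(\theta,r)$. Every ball of radius $r$ is covered by $\card S_0$ balls of radius $r/4$. Starting from any point and iterating such coverings, we obtain a set $T$ containing that point, with $\card T\le\max(\card S_0,\aleph_0)$, such that $\bigcup_{x\in T}B(x,r)=\bigcup_{x\in T}B(x,r/4)$. This union is open and closed, so it contains the component of the starting point. If $S_0$ is infinite, put $S=S_0$. Otherwise let $S$ be any infinite separated subset of the nonseparable ball $B(\theta,r)$. This proves the claim.

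Fix a component $Y$ and its cover by $\tau$ balls of radius $r/4$. A \textit{pattern} consists of a subdivision of some $I^m$ into congruent subcubes and an assignment of one of these balls to each subcube. A singular cube \textit{fits} the pattern if it sends each subcube into the assigned ball. There are at most $\tau$ patterns, and every singular cube in $Y$ fits one of them. For each pattern $\alpha$ which some singular cube in $Y$ fits, choose such a cube $u_\alpha$ and a map $g_\alpha\colon I^m\to\Iso(X)$ with $d(g_\alpha(q)\theta,u_\alpha(q))<r/2$ for all $q$. Let $\Gamma_\alpha$ be the compact image of $g_\alpha$.

If $u\colon I^m\to Y$ fits $\alpha$, then $q\mapsto g_\alpha(q)^{-1}u(q)$ takes values in $B(\theta,r)$. So, for any $s\in S$, this map is homotopic in $B(\theta,\eps/2)$ to the constant $s$. Applying the isometries $g_\alpha(q)$, we see that $u$ is $\eps$-homotopic to the singular cube $q\mapsto g_\alpha(q)s$, whose image is $\Gamma_\alpha s\subset Y$.

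We now argue as in \cite[Section~5]{b-r}. For a compact set $L\subset X$, only finitely many $s\in S$ satisfy $d(\Gamma_\alpha s,L)<\delta$, because all such $s$ lie within $\delta$ of the compact set $\Gamma_\alpha^{-1}L$. Well-order the pairs $(\alpha,n)$, $n\in\NN$, so that each has fewer than $\tau$ predecessors. We may then choose recursively points $s_{\alpha,n}\in S$ such that the compact sets $\Gamma_\alpha s_{\alpha,n}$ are at mutual distances at least $\delta$. Do this in every component $Y$, and let $F_n$ be the union of the sets $\Gamma_\alpha s_{\alpha,n}$ over all $Y$ and $\alpha$. These sets are as required in Lemma~\ref{lem:metric}.
\end{proof}

A subgroup $H$ of a topological group $G$ is \textit{balanced} if for every neighbourhood $U$ of the neutral element there is another one, $U'$, with $HU'\subset UH$. Suppose that $G$ is metrizable and that $H$ is balanced, completely metrizable and locally $k$-connected for every finite $k$. It is shown in \cite[proofs of Corollaries 2.1 and 2.2]{b-r} that $G/H$ then has a compatible metric with both homogeneity properties. Therefore:

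\begin{Cor}
For $G$ and $H$ as above, $G/H$ is a manifold modelled on a Hilbert space iff it is a completely metrizable ANR.
\end{Cor}

For trivial $H$ this is the theorem of Dobrowolski and Toru\'nczyk without separability, asked about in \cite{b-z} and \cite{pn}.

\begin{Rem}
Isometric homogeneity alone is not enough in Theorem~\ref{thm:homog}. The universal $\RR$-tree of valency continuum is complete and isometrically homogeneous \cite{d-p}. It is hyperconvex \cite{kirk}, hence an AR, but it is not a manifold. This space is nonseparable.
\end{Rem}

Our methods leave two natural problems unsettled.

\textbf{Question 1.} Is every separable, complete, isometrically homogeneous ANR a manifold modelled on a Hilbert space?

\textbf{Question 2.} Let $X$ be a completely metrizable ANR of uncountable weight $\kappa$ which has the $\aleph_0$-discrete $\omega$-cells property and the $\kappa$-discrete $m$-cells property for every finite $m$. Must $X$ be an $l^2(\kappa)$-manifold?

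\end{document}
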